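\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\tD}{\widetilde{\mathcal D}}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathbf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{theoalph}{Theorem}
\newtheorem{coralph}[theoalph]{Corollary}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\numberwithin{equation}{section}

\begin{document}

\title[Rigidity of generic open dispersing billiards]{The Marked Length Spectrum determines the trapped trajectories of a generic open dispersing billiard}
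\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study billiards outside $m\geq3$ strictly convex planar obstacles with no eclipse. For each integer $r\geq 3$, we prove that a generic $C^r$ table has the following property: any $C^r$ table with the same Marked Length Spectrum has the same trapped trajectories, up to a single isometry of the plane. This describes the isospectral class completely, and it determines the curvature at every periodic point. We assume no symmetry, no closeness of the two tables, and nothing about the size of the trapped set. We also give explicit rigid tables, and Banach spaces of $C^\infty$ tables in which rigidity is generic.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A particle moving among $m\geq3$ strictly convex obstacles in the plane usually escapes. Under the non-eclipse condition, the trajectories that never escape form a horseshoe, and each of them is specified by the list of obstacles that it visits. The \textit{Marked Length Spectrum} assigns to each periodic list the length of the corresponding orbit.

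B\'alint, De Simoi, Kaloshin and Leguil \cite{BDKL} asked to what extent this function determines a table of class $C^3$. They extracted from it the Lyapunov exponents of periodic orbits, studied the curvature at points of period two, and explained why their method does not separate the curvatures along longer orbits. Outside the analytic category, an arc that no trapped trajectory touches can be deformed freely. The inverse problem therefore takes the following form:
\begin{center}
\textit{If two tables have the same Marked Length Spectrum, is there an isometry\\ that carries the trapped trajectories of one onto those of the other?}
\end{center}
We show that the answer is positive in every class $C^r$, $3\leq r<\infty$, when one of the two tables is generic.
\medskip

\textbf{Rigidity when periodic orbits fill the space.}
Otal \cite{O} and Croke \cite{Cr} proved that marked lengths determine a closed negatively curved surface. Finamore--Leguil \cite{FiL} adapted Otal's method to Sinai billiards with finite horizon, for a spectrum enriched by closed paths that slide along the scatterers. These proofs integrate against the Liouville measure. In an open billiard the trapped set is negligible for that measure, so a different mechanism is needed.
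\medskip

\textbf{Analytic open billiards.}
De Simoi--Kaloshin--Leguil \cite{DKL} proved spectral determination for analytic tables in which a pair of obstacles has two axes of symmetry, under a non-degeneracy condition. Osterman \cite{Os} showed that an analytic table with three obstacles is determined by its Marked Length Spectrum together with two of the obstacles. Both works use expansions at an orbit of period two, followed by analytic continuation.
\medskip

\textbf{Smooth conjugacy of horseshoes.}
The closest result for non-analytic tables is due to Florio--Leguil \cite{FL}: equal marked lengths force the conjugacy between the trapped sets to be smooth in the sense of Whitney. They leave open whether it comes from an isometry. This is the step that we carry out for generic tables. In fact, for such tables every $C^1$ conjugacy that respects the coding comes from a similarity.
\medskip

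\textbf{Cantor sets and ridge functions.}
We borrow four ideas. The comparison of areas of quadrilaterals is taken from \cite{O,FL}. The passage from regularity along two laminations to polynomial approximation is due to Journ\'e \cite{J}, and to Nicol--T\"or\"ok \cite{NT} on Cantor sets. The use of incommensurable multipliers to adjust the relative scale of two Cantor sets is familiar from the study of their arithmetic sums \cite{MY,PS}. Finally, a function that factors through a linear form is called a ridge function, and alternating sums over a parallelotope are a classical way to annihilate sums of such functions \cite{BP}. We prove the versions that we need, and quote only standard facts of hyperbolic dynamics.

\section{Preliminaries}

\subsection{Tables, symbolic coding and lengths}

Fix $m\geq3$ and identify the plane with $\mathbb C$. A \textit{table} $\D$ is the complement of $m$ numbered compact convex obstacles whose boundaries have positive curvature, such that the convex hull of any two obstacles meets none of the others.

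We regard the $m$ support functions as one function $h$ on a disjoint union of $m$ circles. The boundary point with outward normal $e^{\ii\theta}$ is $q=(h+\ii h')e^{\ii\theta}$. The curvature $\K$ and the arclength $s$ satisfy $1/\K=h+h''=ds/d\theta$. For real $r\geq2$, the boundary is $C^r$ exactly when $h$ is (in the H\"older sense if $r\notin\Z$). These tables form an open subset $\B^r$ of the Banach space $C^r$. From now on,
$$r\geq3,\qquad k:=r-1,\qquad n:=\lfloor k\rfloor .$$
A family of tables is \textit{$r$-bounded} if it is bounded in $C^r$ and relatively compact in $\B^2$.

Let $\Sigma$ be the set of $x\in\{1,\dots,m\}^\Z$ with $x_i\neq x_{i+1}$ for all $i$. Let $\sigma$ be the shift and put $(\I x)_i:=x_{-i}$. We call $x$ \textit{palindromic} if $\I x=x$. Each $x\in\Sigma$ is the itinerary of exactly one trajectory, and this trajectory has no tangential collision \cite{Mo}.

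A collision is described by $z=(\theta,\varphi)$, where $\omega=\theta+\varphi$ is the direction of the outgoing velocity. Write $z(x)$, $\theta(x)$, $q(x)$, and so on, for the data of the collision of index $0$. Write $\ell(x)$ for the length of the following segment. A subscript $i$ on these quantities refers to the collision of index $i$. The \textit{trapped set} is $z(\Sigma)$. The \textit{Marked Length Spectrum} assigns to a sequence $x$ of period $p$ the number $\ell_0(x)+\dots+\ell_{p-1}(x)$.

\subsection{The billiard map and its differential}

Describe an oriented line by its direction and its angular momentum. The outgoing and incoming lines at a collision are
\begin{equation}\label{lines}
\begin{aligned}
\Pi^+(\theta,\varphi)&=(\theta+\varphi,\ h\sin\varphi-h'\cos\varphi),\\
\Pi^-(\theta,\varphi)&=(\theta-\varphi+\pi,\ h\sin\varphi+h'\cos\varphi).
\end{aligned}
\end{equation}
These maps are local $C^k$ diffeomorphisms for $|\varphi|<\pi/2$. The billiard map $\F$ is given by $\Pi^-\circ\F=\Pi^+$, and $\F\circ z=z\circ\sigma$.

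Put $\xi_i:=\cos\varphi_i\,ds_i$. Differentiating $q_1-q_0=\ell_0e^{\ii\omega_0}$ gives
\begin{equation}\label{first}
d\omega_0=-\frac{\xi_0+\xi_1}{\ell_0},\qquad d\ell_0=\sin\varphi_1\,ds_1-\sin\varphi_0\,ds_0 .
\end{equation}
Since $d\omega_0+d\omega_{-1}=2\,d\theta_0$, it follows that
\begin{equation}\label{jacobi}
\frac{\xi_1}{\ell_0}+\frac{\xi_{-1}}{\ell_{-1}}+G\,\xi_0=0,\qquad G:=\frac1{\ell_0}+\frac1{\ell_{-1}}+\frac{2\K}{\cos\varphi}.
\end{equation}
The area form $\Omega:=\cos\varphi\,ds\wedge d\varphi=-\xi_0\wedge\xi_1/\ell_0$ is invariant.

\subsection{Basic facts on the hyperbolic structure}\label{basic}

We use the following standard properties; see \cite{Mo,CM,KH}.

(H1) The map $z$ is a H\"older homeomorphism onto a locally maximal hyperbolic set. The unstable and stable directions are spanned by H\"older vector fields $e^u,e^s$, normalized by $d\theta(e^u)=d\theta(e^s)=1$. For $i\in\Z$ write
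$$D\F^i e^u=\mu^{(i)}\,e^u\circ\sigma^i,\qquad D\F^ie^s=\lambda^{(i)}\,e^s\circ\sigma^i,$$
and set $\mu=\mu^{(1)}$, $\lambda=\lambda^{(1)}$. There is $\vartheta<1$ with $|\mu^{(-L)}|+|\lambda^{(L)}|\leq C\vartheta^L$ for $L\geq0$. Unstable fronts are dispersing, so $\xi_1/\xi_0<-1$ on $e^u$. By time reversal, $\xi_0/\xi_1<-1$ on $e^s$. Hence
\begin{equation}\label{signs}
\mu<0,\qquad\lambda<0,\qquad \chi:=\mu/\lambda>1 .
\end{equation}

(H2) The local unstable manifolds have linearizing parametrizations $U_x$ (see \cite{KL}). They satisfy $U_x(0)=z(x)$, $U_x'(0)=e^u(x)$ and
\begin{equation}\label{lin}
U_x(t)=\F^L\circ U_{\sigma^{-L}x}\big(\mu^{(-L)}(x)\,t\big),\qquad L\geq0,
\end{equation}
for $t$ in a fixed interval around $0$. They are bounded in $C^k$ and depend continuously on $x$ in $C^2$. Explicitly, the parameter $t$ is the limit of $(\theta\circ\F^{-L}-\theta(\sigma^{-L}x))/\mu^{(-L)}(x)$ on the leaf.

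Fix a large $n_0$ and let $W^u(x):=\{y:y_i=x_i\text{ for }i\leq n_0\}$. For $y\in W^u(x)$, define $t_x(y)$ by $z(y)=U_x(t_x(y))$. Time reversal gives parametrizations $S_x$ of the stable manifolds, the sets $W^s(x)=\I W^u(\I x)$, and the coordinates $t^s_x(y)=t_{\I x}(\I y)$.

If $y\in W^u(x)$ first differs from $x$ at index $N$, then $|t_x(y)|\asymp|\mu^{(N)}(x)|^{-1}$ by \eqref{lin}. Every $N>n_0$ occurs. So $|t_x|$ takes a value comparable to any given small number.

(H3) There is $\beta\in(0,1)$ such that, when $|z(y)-z(x)|$ and $|t|$ are $O(\eps)$,
\begin{equation}\label{flat}
U_y(t)=z(y)+te^u(x)+O(\eps^{1+\beta}),\qquad S_y(t)=z(y)+te^s(x)+O(\eps^{1+\beta}).
\end{equation}
For $y\in W^u(x)$ and $y'\in W^s(x)$, let $[y',y]$ be the sequence with the past of $y'$ and the future of $y$. The points $x,y,[y',y],y'$ are the vertices of a \textit{quadrilateral} bounded by unstable and stable arcs. If its size is $O(\eps)$, then \eqref{flat} shows that the parameters of opposite sides differ by $O(\eps^{1+\beta})$.

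(H4) On an $r$-bounded family, all these constants and a positive lower bound for $\chi-1$ can be chosen uniformly. The functions $z,e^u,e^s,\mu,\lambda$ and $(x,y)\mapsto t_x(y)$ are equicontinuous there, and vary continuously with $h\in C^2$. By \eqref{lines} and the shadowing lemma, a small change $\delta h$ within the family moves $z(x)$ by $O(\|\delta h\|_{C^1})$.

\smallskip
We also need the differentiability of stable holonomy, in the following form.

\begin{lemma}\label{holonomy}
Let $y\in W^u(x)\setminus\{x\}$. Let $\bar x,\bar y$ be obtained from $x,y$ by replacing the symbols of negative index with one other admissible past. Then, uniformly as $t_x(y)\to0$,
$$t_{\bar x}(\bar y)=\big(H(x,\bar x)+o(1)\big)\,t_x(y),\qquad H(x,\bar x):=\prod_{i\geq0}\frac{\mu(\sigma^ix)}{\mu(\sigma^i\bar x)} .$$
The function $H$ is positive and continuous, and $H(x,x)=1$.
\end{lemma}

\begin{proof}
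The product converges uniformly because $\mu$ is H\"older. Choose $N$ so that $\sigma^Nx$ and $\sigma^Ny$ first differ at index $n_0+1$. Then $t_x(y)=t_{\sigma^Nx}(\sigma^Ny)/\mu^{(N)}(x)$. The numerator is bounded away from zero. It changes by $o(1)$ when the past is replaced, since $N\to\infty$.
\end{proof}

\section{Statement of the results}

\subsection{The case of generic tables}

A tilde marks the objects attached to a second table $\tD$. The two tables are \textit{$C^1$ conjugate} if $\tilde z\circ z^{-1}$ extends to a $C^1$ local diffeomorphism near the trapped set. We say that $\D$ is \textit{rigid} in a class of tables if the following holds for every $\tD$ in the class:
\begin{enumerate}
\item if $\D$ and $\tD$ have the same Marked Length Spectrum, there is an isometry $\Psi$ of the plane with $\tilde q(x)=\Psi(q(x))$ for all $x\in\Sigma$;
\item if $\D$ and $\tD$ are $C^1$ conjugate, the same is true with a similarity $\Psi$.
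\end{enumerate}

\begin{theoalph}\label{A}
For all integers $m\geq3$ and $r\geq3$, there is a dense $G_\delta$ subset of $\B^r$ whose elements are rigid in $\B^r$.
\end{theoalph}

The second table is an arbitrary element of $\B^r$. The conclusion cannot be strengthened, since it characterizes isospectrality.

\begin{coralph}\label{Bcor}
Let $\D$ be rigid in $\B^r$. A table $\tD\in\B^r$ has the same Marked Length Spectrum as $\D$ if and only if, after an isometry, $\tilde h=h$ on $\theta(\Sigma)$. In that case the two boundaries have the same jet of order $\lfloor r\rfloor$ at every point of $q(\Sigma)$. In particular, the Marked Length Spectrum of $\D$ determines the sides, the angles and the curvatures along every periodic orbit.
\end{coralph}

\subsection{Explicit examples and infinitely smooth tables}

Let $\Lambda_{12},\Lambda_{13}>1$ be the multipliers of the period two orbits $(12)$ and $(13)$. We call a table \textit{non-resonant} if $\log\Lambda_{12}/\log\Lambda_{13}$ is irrational. By \eqref{jacobi}, the multiplier of a period two orbit satisfies
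$$\Lambda+\Lambda^{-1}+2=4(1+\ell\K_0)(1+\ell\K_1).$$
Sliding the third obstacle along the orbit $(13)$ changes $\Lambda_{13}$ strictly monotonically and fixes $\Lambda_{12}$. So an arbitrarily small translation of one obstacle makes any table non-resonant.

\begin{theoalph}\label{C}
Let $r>3$ be a non-integer. Every non-resonant table of the form
$$h(\theta)=h^0(\theta)+\kappa\sum_{l\geq1}\frac{\cos(l!\,\theta)}{(l!)^{r}},\qquad h^0\in C^\infty,\quad\kappa\neq0,$$
is rigid in $\B^r$.
\end{theoalph}

For a sequence $M=(M_i)_{i\geq0}$ of positive numbers, consider the Banach space of $C^\infty$ functions with $\|h^{(i)}\|_\infty=o(M_i)$, with norm $\|h\|_M=\sup_i\|h^{(i)}\|_\infty/M_i$. Let $\B^M$ be the open set of tables in this space. Any given $C^\infty$ table belongs to $\B^M$ when $M$ is large enough.

\begin{theoalph}\label{Dthm}
Every positive sequence is dominated by a sequence $M$ for which the elements of a dense $G_\delta$ subset of $\B^M$ are rigid in $\B^M$.
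\end{theoalph}

\begin{remark}
The proofs use that $\tD$ is as regular as $\D$. They give no statement about generic tables in the Fr\'echet space $C^\infty$, about analytic tables, or about the unmarked length spectrum.
\end{remark}

\subsection*{Organization of the paper}
Section \ref{sec:conj} turns equality of lengths into regularity of the conjugacy. Section \ref{sec:vert} treats conjugacies that preserve the direction $\partial_\varphi$. In Section \ref{sec:grids} we find prescribed finite configurations in the trapped set. We use them in Section \ref{sec:osc} to study tables with a small fast oscillation. The theorems are deduced in Section \ref{sec:end}.

\section{Regularity of the conjugacy}\label{sec:conj}

\subsection{Idea of the proof}

A smooth conjugacy need not send rays issuing from one boundary point to rays issuing from one boundary point. The main task is to show that it does so infinitesimally, that is, that it preserves the \textit{vertical} direction $\partial_\varphi$.

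Add to $h$ the term $\kappa\eps^r\cos(\theta/\eps)$, and magnify the phase space by $1/\eps$. At the highest order of differentiability, each collision of either table contributes a ridge function, constant along the corresponding vertical direction. The conjugacy forces the sum of these contributions to vanish, after a suitable divided difference is taken.

Suppose that the vertical direction of one collision of $\D$ differs from all the others. We then build a parallelotope with one edge in each of the other directions. Summing over its vertices with alternating signs leaves only the oscillation, which is a contradiction. The vertices must lie near the trapped set, and we show that this can be arranged however thin that set is.

Once the vertical direction is preserved, differentiating \eqref{jacobi} leaves two possibilities. Either the tables are similar along their trapped sets, or the curvature of $\D$ has one derivative too many.

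\subsection{Quadrilaterals at palindromic points}

The next statement is a form of the result of \cite{FL}.

\begin{prop}\label{affine}
Suppose that $\D,\tD\in\B^3$ have the same Marked Length Spectrum, or are $C^1$ conjugate. Then there is a function $a\colon\Sigma\to\R\setminus\{0\}$ such that
\begin{equation}\label{aff}
\tilde t_x(y)=a(x)\,t_x(y)\qquad\text{for all }x\in\Sigma,\ y\in W^u(x).
\end{equation}
\end{prop}

\begin{proof}
For $y_1,y_2\in W^u(x)\setminus\{x\}$, write $t_i=t_x(y_i)$ and $\tilde t_i=\tilde t_x(y_i)$. Applying $\sigma^{-L}$ to the three points changes neither $t_2/t_1$ nor $\tilde t_2/\tilde t_1$. So it suffices to show that
\begin{equation}\label{ratio}
\tilde t_2/\tilde t_1-t_2/t_1\to0
\end{equation}
along any sequence of triples with $|t_1|\asymp|t_2|\to0$. For a $C^1$ conjugacy this follows from uniform differentiability.

Suppose that the marked lengths agree. Consider a quadrilateral $x,y,w,y'$, with $w=[y',y]$. By \eqref{first}, the form $\alpha=\sin\varphi\,ds$ satisfies $\F^*\alpha-\alpha=d\ell$. Iterating the unstable sides backward and the stable sides forward, we get
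$$-\oint\alpha=\sum_{i\in\Z}\big(\ell_i(x)-\ell_i(y)+\ell_i(w)-\ell_i(y')\big).$$
The left side is the signed $\Omega$-area. By Liv\v sic's theorem \cite{KH}, the H\"older function $\tilde\ell-\ell$, whose periodic sums vanish, equals $f\circ\sigma-f$ with $f$ continuous. Such a function contributes zero to the right side. Thus corresponding quadrilaterals have the same area in the two tables.

By Lemma \ref{holonomy}, we may change the past when proving \eqref{ratio}. We therefore take $x$ palindromic. Then $\I y_l\in W^s(x)$ has stable coordinates $t_l$ and $\tilde t_l$. For the quadrilateral with vertices $x,y_i,\I y_l$, equality of areas reads
$$\Omega(e^u,e^s)\,t_it_l+o(t_i^2+t_l^2)=\widetilde\Omega(\tilde e^u,\tilde e^s)\,\tilde t_i\tilde t_l+o(\tilde t_i^2+\tilde t_l^2).$$
The cases $i=l$ give $|\tilde t_i|\asymp|t_i|$. Dividing the case $(1,2)$ by the case $(1,1)$ gives \eqref{ratio}.
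\end{proof}

We call two tables \textit{affinely conjugate} if \eqref{aff} holds. Then also $\tilde t^s_x=b(x)t^s_x$, with $b:=a\circ\I$. Take $y$ at a definite distance from $x$ in \eqref{aff}. This shows that $a$ is continuous, and that $a^{\pm1}$ are bounded and equicontinuous when both tables range over an $r$-bounded family. By \eqref{lin},
\begin{equation}\label{cocycle}
a\circ\sigma=a\,\tilde\mu/\mu,\qquad b\circ\sigma=b\,\tilde\lambda/\lambda .
\end{equation}
So the linear maps $A(x)$ defined by $Ae^u=a\tilde e^u$ and $Ae^s=b\tilde e^s$ intertwine $D\F$ and $D\widetilde\F$.

A continuous function on $\Sigma$ is \textit{leafwise $C^k$} if, on each $W^u(x)$ and each $W^s(x)$, it is the restriction of a function of $t_x$, respectively $t_x^s$, with uniformly bounded $C^k$ norm. For affinely conjugate tables in $\B^r$, both $z$ and $\tilde z$ are leafwise $C^k$, because $\tilde z(y)=\widetilde U_x(a(x)t_x(y))$. Here and below, angles are lifted locally to $\R$.

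\subsection{Approximation by polynomials}

\begin{lemma}[cf.\ \cite{J,NT}]\label{journe}
Let $\D,\tD\in\B^r$ be affinely conjugate, and let $k'\in(1,k)$ be a non-integer. For every $x$ and every small $\eps$, there is a polynomial map $P$ of degree at most $\lfloor k'\rfloor$, with coefficients bounded by $C$, such that
$$|\tilde z(y)-P(z(y))|\leq C\eps^{k'}\qquad\text{whenever }|z(y)-z(x)|\leq\eps .$$
The constants are uniform on $r$-bounded families.
\end{lemma}

\begin{proof}
Put $d=\lfloor k'\rfloor$, and place the origin at $z(x)$. Suppose that $P$ has degree at most $d$ and coefficients at most $M'$. Suppose also that $f=\tilde z-P\circ z$ is bounded by $M\eps^{k'}$ on the ball of radius $\eps$.

By (H2), there are $d+1$ stable and $d+1$ unstable leaves that pass within $c\eps$ of the origin and are $c'\eps$-separated. Here $c,c'>0$ are small fixed constants. Let $z(y)=\eps(ue^u(x)+ve^s(x))$ lie in the ball of radius $c\eps$. Interpolate $f$ along the unstable leaf of $y$, at its crossings with the chosen stable leaves. Then interpolate along each of those stable leaves, at its crossings with the chosen unstable leaves.

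Each interpolation has error $O((1+M')\eps^{k'})$, by leafwise regularity. By \eqref{flat}, the Lagrange weights differ by $O(\eps^\beta)$ from fixed polynomials in $u$, respectively $v$. We obtain a polynomial $Q(u,v)$, with coefficients $O(M\eps^{k'})$, such that
$$|f(y)-Q(u,v)|\leq C(1+M'+M\eps^\beta)\,\eps^{k'} .$$
Add to $P$ the part of $Q$ of total degree at most $d$. The coefficients of $P$ change by $O(M\eps^{k'-d})$. For $\tau<c$, the new error on the ball of radius $\tau\eps$ is at most
\begin{equation}\label{newerror}
C(1+M'+M\eps^\beta+M\tau^{d+1})\,\eps^{k'} .
\end{equation}

Iterate over the radii $\eps=\tau^N\eps_0$, starting from $P=0$. The changes of the coefficients form a geometric series, so we may keep $M'=C_\tau M\eps_0^{k'-d}$ throughout. Choose $\tau$ small, then $\eps_0$ small, then $M$ large. Then the hypothesis holds at the first step, and \eqref{newerror} is at most $M(\tau\eps)^{k'}$. This closes the induction.
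\end{proof}

\section{Conjugacies that preserve the vertical direction}\label{sec:vert}

The vertical direction is spanned by $e^u-e^s$. So $A$ preserves it exactly when $a=b$.

\begin{prop}\label{vertical}
To each pair of affinely conjugate tables in $\B^r$ with $a\equiv b$, one can attach a continuous function $Z$ on $\Sigma$ with the following properties.
\begin{enumerate}
\item If $Z\equiv0$, then $\tilde q=\Psi\circ q$ for some similarity $\Psi$.
\item If $Z(x)\neq0$, there are a neighborhood $W$ of $x$ in $W^u(x)$ and a $C^k$ function $g$ such that $h''=g$ on $\theta(W)$.
\end{enumerate}
On an $r$-bounded family the functions $Z$ are equicontinuous. Moreover, $W$ and a bound for $\|g\|_{C^k}$ can be chosen to depend only on $x$ and on a lower bound for $|Z(x)|$.
\end{prop}

Note that $h''$ is a priori only of class $C^{k-1}$.

\begin{proof}
If $f$ is differentiable along the leaves, let $df(x)$ be the covector whose values on $e^u$ and $e^s$ are the two leafwise derivatives. For a function on the phase space of $\D$, this is the usual differential. For a function on that of $\tD$, it is the usual differential composed with $A$. For leafwise $C^k$ functions, $df$ is continuous, being a uniform limit of difference quotients.

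\textit{Step 1: normalization.} By \eqref{signs}, \eqref{cocycle} and transitivity, $a$ has constant sign. After reflecting $\tD$ if necessary, $a>0$. As $a=b$, we have $d\tilde\theta=a\,d\theta$. Hence $\tilde\xi_i=\rho_i\xi_i$, where
$$\rho:=\frac{a\,\K\cos\tilde\varphi}{\widetilde\K\cos\varphi}>0 .$$
The ratio $\widetilde\Omega/\Omega=\rho_0\rho_1\ell_0/\tilde\ell_0$ is continuous and invariant, hence constant. A dilation of $\tD$ makes it equal to $1$. In an $r$-bounded family, the dilation factors are bounded above and below. Comparing \eqref{jacobi} for the two tables, we now have
\begin{equation}\label{rho}
\tilde\ell_0=\rho_0\rho_1\ell_0,\qquad \rho^2\widetilde G=G .
\end{equation}

The function $f=\log(\tilde\ell/\ell)$ is leafwise $C^k$. For $y\in W^u(x)$, the first identity in \eqref{rho} gives
$$\log\rho(y)-\log\rho(x)=\sum_{i\geq1}(-1)^{i-1}\big(f(\sigma^{-i}y)-f(\sigma^{-i}x)\big).$$
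As a function of $t_x(y)$, the term of index $i$ has $C^k$ norm $O(\vartheta^i)$. Forward iterates give a similar series on $W^s(x)$. So $\rho$ is leafwise $C^k$.

\textit{Step 2: the vertical derivative of $\rho$.} We have $d\tilde s=\psi\,ds$, where $\psi:=\rho\cos\varphi/\cos\tilde\varphi$ is leafwise $C^k$. Take a quadrilateral at $x$ whose sides have parameters $|t|\asymp|t'|\asymp\eps$. Along each side, $\tilde s$ is the restriction of a $C^2$ function of $s$, and the second derivatives of these functions are equicontinuous. For consecutive vertices $y,y'$, the trapezoid rule therefore gives
$$\tilde s(y')-\tilde s(y)=\tfrac12\big(\psi(y)+\psi(y')\big)\big(s(y')-s(y)\big)+o(\eps^2).$$
Add the four identities. The left sides cancel. Up to sign, the main terms on the right add up to the area of a quadrangle in the $(s,\psi)$-plane, which is $(ds\wedge d\psi)(te^u,t'e^s)+o(\eps^2)$. Hence $ds\wedge d\psi=0$.

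Write $Vf:=df(\partial_\varphi)$. On the vector $\partial_\varphi$, formulas \eqref{first} and \eqref{jacobi} give
\begin{equation}\label{onV}
\xi_0=0,\qquad\xi_1=-\ell_0,\qquad\xi_{-1}=\ell_{-1}.
\end{equation}
Thus $V\tilde\theta=0$ and $V\tilde\varphi=V\tilde\omega=\rho_1\ell_0/\tilde\ell_0=1/\rho$. The identity $V\psi=0$ becomes
\begin{equation}\label{Z}
V\log\rho=Z,\qquad\text{where}\quad Z:=\tan\varphi-\frac{\tan\tilde\varphi}{\rho}.
\end{equation}

\textit{Step 3: proof of (1).} If $Z\equiv0$, then $V\rho=0$ and $\tan\tilde\varphi=\rho\tan\varphi$. Applying $V$ to the last identity gives
$$\frac{1+\rho^2\tan^2\varphi}{\rho}=\rho\,(1+\tan^2\varphi).$$
So $\rho=1$, and therefore $\tilde\varphi=\varphi$ and $\tilde\ell=\ell$. Corresponding trajectories thus have the same sides and the same turning angles. Choose an isometry that matches them for one itinerary with a dense orbit. By continuity, it matches all of them.

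\textit{Step 4: proof of (2).} From \eqref{first} and \eqref{onV} we get
$$VG=G\tan\varphi+B,\qquad B:=\frac{\tan\varphi_1-\tan\varphi_0}{\ell_0}+\frac{\tan\varphi_{-1}-\tan\varphi_0}{\ell_{-1}} .$$
Likewise $V\widetilde G=(\widetilde G\tan\tilde\varphi+\widetilde B)/\rho$. Apply $V$ to $\rho^2\widetilde G=G$ and use \eqref{Z}. This gives
$$2ZG+\frac{G\tan\tilde\varphi}{\rho}+\rho\widetilde B=G\tan\varphi+B,\qquad\text{that is,}\qquad ZG=B-\rho\widetilde B .$$
The functions $Z,B,\widetilde B,\rho$ are leafwise $C^k$. So near a point where $Z\neq0$, the restriction of $G$ to $W^u(x)$ is a $C^k$ function of $t_x$. The same then holds for $\K$ and for $h''=1/\K-h$. Since $\theta\circ U_x$ is a $C^k$ diffeomorphism, (2) follows. All the $C^k$ bounds used are uniform on $r$-bounded families.
\end{proof}

Define the \textit{defect} of a pair of affinely conjugate tables by
$$\delta(\D,\tD):=\begin{cases}\max|a/b-1|&\text{if }a\not\equiv b,\\ \max|Z|&\text{if }a\equiv b.\end{cases}$$
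A similarity that preserves the length of a periodic orbit is an isometry. Propositions \ref{affine} and \ref{vertical} therefore give the following criterion.

\begin{corollary}\label{criterion}
A table $\D$ is rigid in a class of $C^3$ tables if $\delta(\D,\tD)=0$ for every $\tD$ in the class that is affinely conjugate to $\D$.
\end{corollary}

\section{Grids in the trapped set}\label{sec:grids}

In this section $\D\in\B^3$ is non-resonant. Put $p=(12)^\infty$ and $p'=(13)^\infty$. A \textit{pattern} is the image of a finite subset of $t_p(W^u(p))$ under an invertible affine map of $\R$. Every pattern appears near every point, at every small scale.

\begin{lemma}\label{copies}
Let $X$ be a pattern, $x\in\Sigma$ and $y_*\in W^u(x)$. For small $\eps>0$ there are $c_\eps\in\R$ and points $y_\eps(u)\in W^u(x)$, $u\in X$, such that
$$y_\eps(u)\to y_*,\qquad t_x(y_\eps(u))=c_\eps+\eps u+o(\eps)\qquad(\eps\to0).$$
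\end{lemma}

\begin{proof}
Let $W$ be a neighborhood of $y_*$ in $W^u(x)$, and let $x'\in\Sigma$. For every large $N$, there is an admissible sequence indexed by $i\leq N$, ending with the symbol $x'_0$, all of whose continuations lie in $W$. Continuing it by $y_1y_2\dots$ defines a map $\Gamma\colon W^u(x')\to W$. This map is a change of past followed by $\sigma^{-N}$.

For nearby $y,y'\in W^u(x)$, both $t_y(y')$ and $(\theta\circ U_x)'(t_x(y))\,(t_x(y')-t_x(y))$ are equivalent to $\theta(y')-\theta(y)$. So Lemma \ref{holonomy} and \eqref{lin} show that
$$\frac{t_x(\Gamma y')-t_x(\Gamma y)}{t_{x'}(y')-t_{x'}(y)}$$
has a nonzero limit as $y,y'\to x'$. By \eqref{signs}, the sign of this limit is $(-1)^N$.

Take two such maps, $\Gamma_1\colon W^u(p)\to W^u(p')$ and $\Gamma_2\colon W^u(p')\to W$. Let $d$ be the product of the two limits. Up to translation, $X=cX_1$ with $X_1\subset t_p(W^u(p))$, and we may arrange that $d/c>0$. In the coordinates $t_p$ and $t_x$, the map $\Gamma_2\circ\sigma^{-2l}\circ\Gamma_1\circ\sigma^{-2i}$ sends $X_1$ to a translate of
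$$d\,\Lambda_{12}^{-i}\Lambda_{13}^{-l}\,(X_1+o(1)),\qquad i,l\to\infty .$$
By non-resonance, for each $i_0$ the gaps of the set $\{i\log\Lambda_{12}+l\log\Lambda_{13}:i,l\geq i_0\}$ tend to zero at infinity. So we can let $i,l\to\infty$ as $\eps\to0$, in such a way that $d\Lambda_{12}^{-i}\Lambda_{13}^{-l}\sim c\eps$. This gives the required expansion with points in $W$. Finally, let $W$ shrink to $y_*$ slowly enough.
\end{proof}

\begin{corollary}\label{grid}
Let $X,Y$ be patterns and $x\in\Sigma$. For small $\eps>0$ there are points $y_\eps(u,v)$, $(u,v)\in X\times Y$, tending to $x$, and a point $z_\eps$, such that
$$z(y_\eps(u,v))=z_\eps+\eps\big(ue^u(x)+ve^s(x)\big)+o(\eps).$$
Each row $\{v=\mathrm{const}\}$ lies in one local unstable set, and each column $\{u=\mathrm{const}\}$ lies in one local stable set.
\end{corollary}

\begin{proof}
Lemma \ref{copies} with $y_*=x$ gives points $y_\eps(u)\in W^u(x)$ for $X$. By time reversal it also gives points $y'_\eps(v)\in W^s(x)$ for $Y$. Set $y_\eps(u,v)=[y'_\eps(v),y_\eps(u)]$. All these points tend to $x$, so the factors $H$ of Lemma \ref{holonomy} tend to $1$. The increments of $z$ along a row are therefore $\eps(u'-u)e^u(x)+o(\eps)$. The columns are treated in the same way.
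\end{proof}

Call a finite set an \textit{$\eta$-pattern} if there is a pattern from which each of its points lies at distance less than $\eta$.

\begin{corollary}\label{double}
If $X$ is an $\eta$-pattern, then so is $X\cup(X+T)$, for every real $T$ with $|T|$ large enough.
\end{corollary}

\begin{proof}
By translation invariance we may take $T>0$. Let $X'$ be a pattern that approximates $X$, and let $c<c'$ be two points of $t_p(W^u(p))$. Put $\eps=(c'-c)/T$. By Lemma \ref{copies}, the set $t_p(W^u(p))$ contains sets
$$c_\eps+\eps X'+o(\eps)\qquad\text{and}\qquad c'_\eps+\eps X'+o(\eps),$$
with $c_\eps\to c$ and $c_\eps'\to c'$. The affine map that sends $c_\eps,c_\eps'$ to $0,T$ has slope $(1+o(1))/\eps$. It turns the union of the two sets into a pattern at distance $o(1)$ from $X'\cup(X'+T)$. Since the inequality that defines an $\eta$-pattern is strict, this suffices.
\end{proof}

\section{Estimates on oscillating tables}\label{sec:osc}

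Let $\D\in\B^r$ be non-resonant. An $r$-bounded sequence of tables $\D^j$ is a \textit{test sequence} at $\D$ if there are $\kappa\neq0$ and $\eps_j\to0$ such that $\|h^j-h\|_{C^1}=o(\eps_j)$ and
\begin{equation}\label{test}
(h^j)''(\theta+\eps_jt)=P_{j,\theta}(t)-\kappa\,\eps_j^{r-2}\cos(\theta/\eps_j+t)+o(\eps_j^{r-2}).
\end{equation}
Here $P_{j,\theta}$ is a polynomial of degree at most $r-2$. The error is uniform in $\theta$ and locally uniform in $t$. The goal of this section is the following result.

\begin{prop}\label{main}
Let $(\D^j)$ be a test sequence. Let $(\tD^j)$ be an $r$-bounded sequence such that $\tD^j$ is affinely conjugate to $\D^j$ for each $j$. Then $\delta(\D^j,\tD^j)\to0$.
\end{prop}

It suffices to prove this along some subsequence, and we pass to subsequences freely. We often omit $j$ and write $\eps=\eps_j$.

The tables $\D^j$ converge to $\D$ in $C^2$. By (H4), their trapped points are within $o(\eps)$ of those of $\D$. So the grids of Corollary \ref{grid}, built for $\D$, have the same expansion in $\D^j$.

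By equicontinuity, we may assume that $a,b,A,\tilde\mu,\tilde\lambda,\tilde e^u,\tilde e^s,\widetilde\K$ converge uniformly on $\Sigma$. We keep the same letters for the limits. They satisfy \eqref{signs}, \eqref{cocycle} and $b=a\circ\I$.

\subsection{Profiles}

Let $f^j$ be maps that are bounded in $C^k$ on balls of fixed radius around points $z^j$. Let $T^j$ be the Taylor polynomial of degree $n$ of $f^j$ at $z^j$. Along a subsequence, $Df^j(z^j)$ has a limit $Df$, and the limit
$$[f](\zeta):=\lim_{j}\ \eps^{-k}\,(f^j-T^j)(z^j+\eps\zeta)$$
exists locally uniformly. We call $[f]$ the \textit{profile} of $f$. It satisfies $|[f](\zeta)|\leq C|\zeta|^k$. On any ball of given radius, it is the sum of a polynomial of degree at most $n$ and a function whose $C^1$ norm is bounded independently of the center.

Identities between profiles are understood modulo polynomials of degree at most $n$. Moving the base points by $\eps(\zeta_0+o(1))$ replaces $[f]$ with $[f](\zeta_0+\cdot)$. Maps bounded in $C^{n+1}$ have zero profile, since $n+1>k$. Finally, there is a chain rule:
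\begin{equation}\label{chain}
[f\circ g]=[f]\circ Dg+Df\,[g].
\end{equation}
To see it, substitute one Taylor expansion into the other. The two remainders give the two terms. In the composition of the Taylor polynomials, the monomials of degree greater than $n$ contribute $O(\eps^{n+1})=o(\eps^k)$.

By \eqref{lines}, $[\Pi^\pm]=(0,\mp\cos\varphi\,[h']\circ d\theta)$. Also $(D\Pi^\pm)^{-1}(0,1)=(\mp1,1)\,\K/\cos\varphi$. Applying \eqref{chain} to $\Pi^-\circ\F=\Pi^+$, we find
\begin{equation}\label{profileF}
[\F]=\K_0\,\big([h']_0\circ d\theta_0\big)\,D\F(1,-1)-\K_1\,\big([h']_1\circ d\theta_1\big)\,(1,1).
\end{equation}
Here $[h']_i$ is the profile of $h'$ at the collision of index $i$. This formula holds for both sequences of tables. For the test sequence, integrating \eqref{test} gives, at any base points and for some phase $\phi$,
\begin{equation}\label{sine}
[h'](t)=-\kappa\sin(t+\phi).
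\end{equation}

\subsection{A relation between ridge functions}

Fix $x\in\Sigma$, and identify $(u,v)$ with the vector $ue^u(x)+ve^s(x)$. The differentials $d\theta_i$ and $d\tilde\theta_i\circ A$ converge to the linear forms
\begin{align*}
\Theta_i(u,v)&=\mu^{(i)}(x)\,u+\lambda^{(i)}(x)\,v,\\
\widetilde\Theta_i(u,v)&=a(x)\tilde\mu^{(i)}(x)\,u+b(x)\tilde\lambda^{(i)}(x)\,v .
\end{align*}
In particular $\Theta_0=u+v$.

For a set $X\subset\R$ with $n+2$ elements, let
$$\Delta_Xf:=\sum_{u\in X}f(u)\prod_{u'\in X\setminus\{u\}}(u-u')^{-1}$$
be the divided difference. It annihilates polynomials of degree at most $n$. For functions of two variables, put $\Delta_{X\times Y}:=\Delta_X\otimes\Delta_Y$. Fix a pattern $X_0\subset[0,1]$ with $n+2$ elements, and let $\eta_0$ be one third of its smallest gap.

\begin{lemma}\label{ridge}
There are a vector $\mathbf v\neq0$ and constants $C$ and $C_L$, $L\geq1$, with the following property. For every $L$ and all patterns $X,Y$, there is a map $\R^2\to\R^2$ of the form
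$$E=\sum_{|i|\leq L}\big(g_i\circ\Theta_i+\tilde g_i\circ\widetilde\Theta_i\big)$$
such that:
\begin{enumerate}
\item $g_0(t)=\mathbf v\sin(t+\phi)$ for some $\phi$;
\item on each disc of radius $3$, the map $E$ is the sum of a polynomial of degree at most $n$ and a map of $C^1$ norm at most $C_L$;
\item $|\Delta_{X'\times Y'}E|\leq C\vartheta^L$ whenever $X'\subset X$ and $Y'\subset Y$ are obtained from translates of $X_0$ by moving each point by less than $\eta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the grid $y(\zeta)$, $\zeta\in X\times Y$, given by Corollary \ref{grid} at scale $\eps_j$. Follow its rows and columns, using \eqref{aff} and \eqref{flat}. With $A=A(x)$, we get points $z^j,\tilde z^j$ such that
\begin{equation}\label{twogrids}
z(y(\zeta))=z^j+\eps\zeta+o(\eps),\qquad\tilde z(y(\zeta))=\tilde z^j+\eps A\zeta+o(\eps).
\end{equation}
Take profiles along the orbit of $z^j$, and define
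$$\Xi^-:=[\F^L]_{-L}\circ D\F^{-L},\qquad\Xi^+:=(D\F^L)^{-1}[\F^L]_0 .$$
The subscript gives the time of the base point. Define $\widetilde\Xi^\pm$ in the same way along the orbit of $\tilde z^j$, and set
$$E^\pm:=A\,\Xi^\pm-\widetilde\Xi^\pm\circ A,\qquad E:=E^-+E^+ .$$

By \eqref{chain} and \eqref{profileF}, the map $E$ has the stated form, up to a polynomial that we discard. Each $g_i$ or $\tilde g_i$ is a profile of $h'$ or $\tilde h'$, multiplied by a vector whose size is bounded in terms of $L$. This gives (2).

The collision of index $0$ contributes $\K[h']_0\,(1,-1)$ to $\Xi^+$ and $-\K[h']_0\,(1,1)$ to $\Xi^-$. By \eqref{sine}, property (1) holds with $\mathbf v=2\kappa\K(x)A\,\partial_\varphi\neq0$.

We turn to (3). Let $y=y(\zeta)$ be a grid point. Apply \eqref{chain} to \eqref{lin}, and to the identity $\F^L\circ S_y(t)=S_{\sigma^Ly}(\lambda^{(L)}t)$. For $|t|\leq3$ we obtain
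\begin{equation}\label{leafprofile}
\begin{aligned}
{}[U_y](t)&=\Xi^-(\zeta+te^u)+O(\vartheta^L),\\
[S_y](t)&=-\Xi^+(\zeta+te^s)+O(\vartheta^L).
\end{aligned}
\end{equation}
Indeed, the first error term is $D\F^L\,[U_{\sigma^{-L}y}](\mu^{(-L)}t)$. The differential has norm at most $C|\mu^{(-L)}|^{-1}$, and the profile is at most $C|\mu^{(-L)}|^k$. Since $k\geq2$, the product is $O(\vartheta^L)$. The second error term is bounded in the same way. The constants are independent of $L,X,Y$, and the same estimates hold for $\tD^j$.

Choose a non-integer $k'\in(k-\beta,k)$. Let $P=P^j$ be given by Lemma \ref{journe}, on a ball of radius $O(\eps)$ that contains the grid. By \eqref{twogrids}, $DP^j(z^j)\to A$. On the grid,
\begin{equation}\label{sizef}
f:=\eps^{-k}(\tilde z-P\circ z)=O(\eps^{k'-k})=o(\eps^{-\beta}).
\end{equation}

Write $X'=\{u_i\}$ and $Y'=\{v_l\}$, with $0\leq i,l\leq n+1$, and put $y_{il}=y(u_i,v_l)$. On row $l$, use the nodes $\tau_{il}:=t_{y_{0l}}(y_{il})/\eps$. They converge to $u_i-u_0$. With $y=y_{0l}$, we have
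$$f(y_{il})=\eps^{-k}\Big(\widetilde U_y\big(a^j(y)\,\eps\tau_{il}\big)-P\circ U_y(\eps\tau_{il})\Big).$$
By \eqref{chain} and \eqref{leafprofile}, there are polynomials $Q_l=Q^j_l$ of degree at most $n$ such that
\begin{equation}\label{row}
f(y_{il})=Q_l(\tau_{il})-E^-(u_i,v_l)+O(\vartheta^L)+o(1).
\end{equation}

Let $w_i$ be the weights of the divided difference for the nodes of row $0$. Let $w'_l$ be the weights for the analogous stable nodes of column $0$. Consider
$$J:=\sum_{i,l}w_iw_l'\,f(y_{il}).$$
By (H3), $\tau_{il}=\tau_{i0}+O(\eps^\beta)$. So, by \eqref{sizef}, replacing the $w_i$ on each row with the weights of that row changes $J$ by $o(1)$. Those weights annihilate $Q_l$. Hence \eqref{row} gives
$$J=-\Delta_{X'\times Y'}E^-+O(\vartheta^L)+o(1).$$
The same computation along the columns gives
$$J=\Delta_{X'\times Y'}E^++O(\vartheta^L)+o(1).$$
For large $j$, all the weights are bounded in terms of $X_0$ alone. Subtracting and letting $j\to\infty$ proves (3).
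\end{proof}

\subsection{Isolating one collision}

\begin{lemma}\label{match}
For every $x\in\Sigma$, one of the forms $\widetilde\Theta_i$, $i\in\Z$, is proportional to $\Theta_0$.
\end{lemma}

\begin{proof}
Suppose not. By \eqref{signs}, no $\Theta_i$ with $i\neq0$ is proportional to $\Theta_0$ either. Fix $L$ and $\eta<\eta_0$. List the $N=4L+1$ forms $\Theta_i$, $0<|i|\leq L$, and $\widetilde\Theta_i$, $|i|\leq L$.

We choose vectors $\zeta_0,\zeta_1,\dots,\zeta_N$ one after another. The vector $\zeta_0$ lies on the diagonal and satisfies $\Theta_0(\zeta_0)\in\frac\pi2+2\pi\Z$. For $l\geq1$, the vector $\zeta_l$ lies in the kernel of the $l$-th form and satisfies $\Theta_0(\zeta_l)\in\pi+2\pi\Z$. None of these kernels is a coordinate axis. So at each step, both coordinates can be taken as large as we wish in absolute value.

Write $\zeta_I=\sum_{l\in I}\zeta_l$. By Corollary \ref{double}, we can make these choices so that both coordinate projections of
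$$\bigcup_{I\subset\{0,\dots,N\}}\big(X_0\times X_0+\zeta_I\big)$$
are $\eta$-patterns. Let $X,Y$ be patterns that approximate them, and let $E$ be given by Lemma \ref{ridge}. Put $\widehat E(\zeta):=\Delta_{X_0\times X_0+\zeta}\,E$. By parts (2) and (3) of that lemma,
\begin{equation}\label{small}
|\widehat E(\zeta_I)|\leq C\vartheta^L+C_L'\eta\qquad\text{for all }I\subset\{0,\dots,N\},
\end{equation}
where $C_L'$ does not depend on $\eta$.

The map $\widehat E$ is again a sum of functions of the forms $\Theta_i$ and $\widetilde\Theta_i$. Its term in $\Theta_0$ is
$$\mathbf v\,\mathrm{Im}\big(\gamma^2e^{\ii(\phi+\Theta_0(\zeta))}\big),\qquad\gamma:=\Delta_{X_0}(e^{\ii t}).$$
By the mean value theorem for divided differences, $\mathrm{Re}(\ii^{-n-1}\gamma)=\cos(t_*)/(n+1)!$ for some $t_*\in[0,1]$. So $\gamma\neq0$.

This term changes sign under translation by each of $\zeta_1,\dots,\zeta_N$. Every other term is invariant under one of these translations. Therefore
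$$2^{-N}\sum_{I\subset\{1,\dots,N\}}(-1)^{|I|}\,\widehat E(\zeta+\zeta_I)=\mathbf v\,\mathrm{Im}\big(\gamma^2e^{\ii(\phi+\Theta_0(\zeta))}\big).$$
Take $\zeta=0$ and $\zeta=\zeta_0$, and use \eqref{small}. We obtain
$$|\mathbf v|\,|\gamma|^2\leq\sqrt2\,\big(C\vartheta^L+C_L'\eta\big).$$
The left side is positive and independent of $L$ and $\eta$. Choosing $L$ large and then $\eta$ small gives a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{main}}

Put $w=a/b$ and $\tilde\chi^{(i)}=\tilde\mu^{(i)}/\tilde\lambda^{(i)}$, for the limit functions. Lemma \ref{match} gives, for each $x$, an integer $i(x)$ with
$$w(x)\,\tilde\chi^{(i(x))}(x)=1 .$$
Since $\min\tilde\chi>1$, this integer is unique and bounded. Its level sets are closed, so it is a continuous function of $x$. By \eqref{cocycle}, $w\circ\sigma=w\tilde\chi/\chi$. Hence
$$\tilde\chi^{(i(\sigma x)+1)}(x)=\frac{\tilde\chi(x)}{w(\sigma x)}=\chi(x)\,\tilde\chi^{(i(x))}(x)>\tilde\chi^{(i(x))}(x).$$
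Thus $i(\sigma x)\geq i(x)$. Following a dense forward orbit, we see that $i$ is constant. At a palindromic point $w=1$, so the constant is $0$, and $w\equiv1$. We have proved that $a^j/b^j\to1$ uniformly.

It remains to rule out a subsequence along which $a^j\equiv b^j$ and $\max|Z^j|$ stays away from $0$. By equicontinuity, we may then assume that $|Z^j(x)|$ stays away from $0$ at a fixed point $x$. Proposition \ref{vertical} gives a fixed neighborhood $W$ of $x$ in $W^u(x)$, and functions $g^j$ bounded in $C^k$, such that $(h^j)''=g^j$ on $\theta^j(W)$.

Take a pattern $X\subset[0,1]$ with $n+3$ elements. By Lemma \ref{copies} and (H4), the set $\theta^j(W)$ contains points $c_j+\eps_j(u+o(1))$, $u\in X$. At these points, $g^j$ equals a polynomial of degree at most $n$ up to an error $O(\eps_j^k)=o(\eps_j^{r-2})$. Compare this with \eqref{test}, divide by $\eps_j^{r-2}$, and pass to the limit. For some $\phi$, the function $\cos(t+\phi)$ then agrees on $X$ with a polynomial of degree at most $n$. By Rolle's theorem, its derivative of order $n+1$ has two zeros in $[0,1]$. This is impossible, since those zeros are $\pi$ apart. \qed

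\section{Consequences for the Marked Length Spectrum}\label{sec:end}

\subsection{Generic rigidity}

Let $r\geq3$ be an integer, and use the norm $\|h\|_{C^r}=\max_{i\leq r}\|h^{(i)}\|_\infty$. For real $N\geq1$, let $\mathbf E^r_N$ be the set of $\D\in\B^r$ that are affinely conjugate to some $\tD\in\B^r$ with
\begin{equation}\label{bad}
\|\tilde h\|_{C^r}\leq N,\qquad\mathrm{dist}_{C^2}(\tilde h,\,C^2\setminus\B^2)\geq1/N,\qquad\delta(\D,\tD)\geq1/N .
\end{equation}
The first two conditions define an $r$-bounded family.

\begin{lemma}\label{escape}
Let $h$ be a non-resonant $C^\infty$ table, $\kappa\neq0$ and $N\geq1$. For every large integer $\nu$, the table $h+\kappa\nu^{-r}\cos(\nu\theta)$ lies outside the $C^r$ closure of $\mathbf E^r_N$.
\end{lemma}

\begin{proof}
Otherwise there are $\nu_j\to\infty$ and tables $h^j\in\mathbf E^r_N$ at $C^r$ distance at most $\nu_j^{-2}$ from $h+\kappa\nu_j^{-r}\cos(\nu_j\theta)$. By Taylor's formula, they form a test sequence with $\eps_j=1/\nu_j$. Then Proposition \ref{main} contradicts \eqref{bad}.
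\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Non-resonant $C^\infty$ tables are dense in $\B^r$. The perturbation in Lemma \ref{escape} has $C^r$ norm $|\kappa|$, which is as small as we wish. So each $\mathbf E^r_N$ is nowhere dense. By Corollary \ref{criterion}, every table outside the union of the closures of $\mathbf E^r_1,\mathbf E^r_2,\dots$ is rigid in $\B^r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Bcor}]
Suppose that the marked lengths agree. After an isometry, $\tilde q=q$. The law of reflection then gives $\tilde\theta=\theta$, so $\tilde h=h$ on $\theta(\Sigma)$.

Conversely, suppose that $\tilde h=h$ on $\theta(\Sigma)$. This set has no isolated point, by (H2). So all the derivatives of order at most $r$ agree on it as well. In particular, the two tables share the boundary points $q(\Sigma)$ and the normals at those points. By convexity and the non-eclipse condition, each trapped trajectory of $\D$ is then a trajectory of $\tD$ with the same itinerary.
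\end{proof}

\subsection{Lacunary tables and infinitely smooth tables}

\begin{proof}[Proof of Theorem \ref{C}]
As $r\notin\Z$, the lacunary series defines a $C^r$ function. We check that the constant sequence $\D^j=\D$ is a test sequence, with $\eps_j=1/j!$.

In $h''$, the term $l=j$ gives the cosine in \eqref{test}. The terms $l>j$ add up to $o(\eps_j^{r-2})$. Replace $(h^0)''$ and the terms $l<j$ with their Taylor polynomials of degree $\lfloor r\rfloor-2$. With $\alpha=\lfloor r\rfloor+1-r>0$, the error is
$$O\Big(\eps_j^{r-2}\sum_{l<j}(l!/j!)^{\alpha}\Big)=o(\eps_j^{r-2}).$$
Now let $\tD\in\B^r$ be affinely conjugate to $\D$. Proposition \ref{main} with $\tD^j=\tD$ gives $\delta(\D,\tD)=0$. We conclude by Corollary \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Dthm}]
Choose non-resonant tables $h_1,h_2,\dots$, given by trigonometric polynomials, that are dense among the tables of each given degree. We construct by induction an increasing sequence $M$ that dominates the given sequence and satisfies $M_i\geq i!$.

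Suppose that $M_0,\dots,M_r$ have been chosen, with $r\geq3$. By Lemma \ref{escape}, there is an integer $\nu_r\geq M_r$ such that the tables
$$h_{l,p,r}:=h_l+p^{-1}M_r\,\nu_r^{-r}\cos(\nu_r\theta),\qquad l,p\in\{1,\dots,r\},$$
lie outside the $C^r$ closure of $\mathbf E^r_{rM_r}$. At all later steps $i>r$, we require $M_i\geq\nu_r^i$. Then $M_r\nu_r^{i-r}\leq M_i$ for every $i\geq 0$, so $\|h_{l,p,r}-h_l\|_M\leq1/p$.

Fej\'er means converge in the norm $\|\cdot\|_M$, so the $h_l$ are dense in $\B^M$. Define $\mathbf E^M_N\subset\B^M$ as in \eqref{bad}, with $\tD\in\B^M$ and $\|\tilde h\|_M\leq N$. For $r\geq N$, this set is contained in $\mathbf E^r_{rM_r}$. Its closure in $\B^M$ therefore misses $h_{l,p,r}$ for all $r\geq\max(l,p,N,3)$. Thus $\mathbf E_N^M$ is nowhere dense, and Corollary \ref{criterion} completes the proof.
\end{proof}

\end{document}
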